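\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\sd}{\mathsf d}
\newcommand{\sm}{\mathsf m}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\Ch}{\mathsf{Ch}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Topological rigidity beyond the Riemannian setting]
{Almost optimal Gagliardo--Nirenberg inequalities on metric measure spaces:
topological rigidity beyond the Riemannian setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\sd,\sm)$ be a $\CD(0,n)$ space whose Cheeger energy is $2$-uniformly
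convex and $2$-uniformly smooth, but not necessarily quadratic. We prove that
$M$ is homeomorphic to $\R^n$ if its volume growth is almost maximal. In
particular, under the natural normalization of the measure, this holds if $M$
supports a Gagliardo--Nirenberg, $L^p$-logarithmic Sobolev or Faber--Krahn-type
inequality with an almost optimal constant. For the optimal constant, $M$ is
bi-Lipschitz equivalent to $\R^n$. We also obtain an $\eps$-regularity theorem
with bi-H\"older charts and a volume sphere theorem. Thus the almost maximal
volume theorems of Perelman and Cheeger--Colding hold, in their topological
form, without infinitesimal Hilbertianity. The results apply to reversible
Finsler manifolds, with no Berwald or flag curvature assumption.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Krist\'aly \cite{K} showed that a Gagliardo--Nirenberg inequality forces a
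quantitative Euclidean volume growth on spaces satisfying the
curvature-dimension condition $\CD(0,n)$ of Lott--Villani \cite{LV} and Sturm
\cite{St}. He deduced topological consequences for Riemannian manifolds, and
treated the optimal constant on Berwald spaces. Our purpose is to determine the
topology in a setting which, like that of the volume estimate, is neither smooth
nor Riemannian. Under a uniform ellipticity condition we shall
\begin{itemize}
\item[(a)] show that $\CD(0,n)$ spaces with \emph{maximal} volume growth are
bi-Lipschitz copies of $\R^n$;
\item[(b)] prove that \emph{almost maximal} volume forces the topology of
$\R^n$, locally and globally, or that of $\mathbb S^n$ in positive curvature.
\end{itemize}
The known results are recalled in \S\ref{s:recall}, and ours are stated in
\S\ref{s:main}.

\subsection{Recalling volume non-collapsing and Riemannian rigidity}
\label{s:recall}

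Throughout, $n\ge2$ is an integer, metric spaces are complete and separable, and
measures are locally finite with full support. Let $\omega_n$ be the volume of
the Euclidean unit ball and set
\[
\Theta(x)=\liminf_{r\to0}\frac{\sm(B_x(r))}{\omega_nr^n}.
\]
Let $1<p<n$ and $p^\star=\frac{pn}{n-p}$. For compactly supported Lipschitz
functions $u$, with pointwise Lipschitz constant $|\nabla u|$, consider
\begin{align}
\|u\|_{L^{\alpha p}}&\le\mathcal C\|\nabla u\|_{L^p}^{\theta}
 \|u\|_{L^{\alpha(p-1)+1}}^{1-\theta},&&1<\alpha\le\tfrac n{n-p},\tag{GN1}\\
\|u\|_{L^{\alpha(p-1)+1}}&\le\mathcal C\|\nabla u\|_{L^p}^{\gamma}
 \|u\|_{L^{\alpha p}}^{1-\gamma},&&0<\alpha<1,\tag{GN2}\\
\int|u|^p\log|u|^p\,d\sm&\le\frac np\log\big(\mathcal C\|\nabla u\|_{L^p}^p\big),
 &&\|u\|_{L^p}=1,\tag{LS}\\
\|u\|_{L^1}&\le\mathcal C\|\nabla u\|_{L^p}\,
 \sm(\operatorname{supp}u)^{1-1/p^\star},\tag{FK}
\end{align}
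where $\theta=\frac{p^\star(\alpha-1)}{\alpha p(p^\star-\alpha p+\alpha-1)}$ and
$\gamma=\frac{p^\star(1-\alpha)}{(p^\star-\alpha p)(\alpha p+1-\alpha)}$. In each
case let $\mathcal C_*$ be the optimal constant on $\R^n$. It is the same for all
norms whose unit ball has volume $\omega_n$, see \cite{CNV,Ge}. For
$\mathcal C\ge\mathcal C_*$ put
\[
\mathsf v(\mathcal C)=(\mathcal C_*/\mathcal C)^q,\qquad\text{with }
q=\tfrac n\theta,\ \tfrac n\gamma,\ \tfrac np,\ n\ \text{ respectively.}
\]

\noindent{\bf Theorem A.} \cite[Theorems 1.1--1.3]{K} \emph{Let $(M,\sd,\sm)$ be
a $\CD(0,n)$ space with $\Theta(x_0)=1$ for some $x_0$. If one of the four
inequalities holds with constant $\mathcal C\ge\mathcal C_*$, then
$\sm(B_x(r))\ge\mathsf v(\mathcal C)\,\omega_nr^n$ for all $x\in M$ and $r>0$.}
\medskip

On a Riemannian manifold, if $\mathsf v(\mathcal C)$ is close to $1$ then $M$ is
contractible by Perelman \cite{Pe} (see Munn \cite{Mu} for explicit constants),
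and diffeomorphic to $\R^n$ by Cheeger and Colding \cite{CC}. The
Cheeger--Colding theory has been extended to $\mathsf{RCD}$ spaces, that is, $\CD$
spaces with quadratic Cheeger energy, by De Philippis--Gigli \cite{DG} and
Kapovitch--Mondino \cite{KM}. For bi-Lipschitz charts in that class see the
preprint \cite{OA}.

On general $\CD$ spaces the relation between volume growth and sharp constants is
now well understood \cite{BK,K2}, but the topology is not. The isometric
splitting theorem, on which the $\mathsf{RCD}$ theory rests, already fails in
normed spaces. Manifold structures have been obtained under additional
assumptions of sectional type: by Kapovitch--Ketterer \cite{KK} under a
$\mathsf{CAT}$ bound, by Fujioka--Tashiro \cite{FT} for Busemann convex spaces,
and by Han--Yin \cite{HY} for $S$-concave Busemann concave spaces.
Magnabosco--Mondino--Rossi \cite{MMR} proved rectifiability of non-collapsed
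spaces under the assumption that tangent cones are unique.

\subsection{Statement of main results}\label{s:main}

We make no curvature assumption besides the $\CD$ condition. Let
$\Ch(f)=\frac12\int|Df|^2d\sm$ be the Cheeger energy. Given $\Lambda\ge1$, we call
$(M,\sd,\sm)$ \emph{$\Lambda$-elliptic} if for all $f,g\in W^{1,2}(M)$,
\begin{equation}\label{E}
\frac2\Lambda\,\Ch(g)\le\Ch(f+g)+\Ch(f-g)-2\,\Ch(f)\le2\Lambda\,\Ch(g).
\end{equation}
These are the $2$-uniform convexity and smoothness inequalities of
Ball--Carlen--Lieb \cite{BCL}. The case $\Lambda=1$ is infinitesimal
Hilbertianity, while in what follows \emph{$\Lambda$ is arbitrary}. On a Finsler
manifold \eqref{E} follows from the usual bound on the uniformity constants
(cf.\ \cite{OS} and \S\ref{s:smooth}), which involves each tangent norm
separately. Every compact reversible Finsler manifold is $\Lambda$-elliptic for
some $\Lambda$.

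\subsubsection{Global rigidity}

\begin{theorem}\label{t:GN}{\rm[Gagliardo--Nirenberg inequalities]}
There are $\eps=\eps(n,\Lambda)>0$ and $L=L(n,\Lambda)$ with the following
property. Let $(M,\sd,\sm)$ be a $\Lambda$-elliptic $\CD(0,n)$ space such that
$\Theta\le1$ almost everywhere and $\Theta(x_0)=1$ for some $x_0$. Suppose that
one of {\rm(GN1), (GN2), (LS), (FK)} holds with constant
$\mathcal C\ge\mathcal C_*$.
\begin{itemize}
\item[(i)] If $\mathsf v(\mathcal C)\ge1-\eps$, then $M$ is homeomorphic to $\R^n$.
\item[(ii)] If $\mathcal C=\mathcal C_*$, then $M$ is $L$-bi-Lipschitz equivalent
to $\R^n$, and any two distinct points lie on a unique geodesic line.
\end{itemize}
\end{theorem}

Behind this statement is the following version of Perelman's theorem.

\begin{theorem}\label{t:vol}{\rm[Almost maximal volume growth]}
There is $\eps=\eps(n,\Lambda)>0$ such that a $\Lambda$-elliptic $\CD(0,N)$ space
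with $n\le N\le n+\eps$ is homeomorphic to $\R^n$ provided that
\begin{equation}\label{pinch}
\sm(B_x(2r))\ge(1-\eps)\,2^n\,\sm(B_x(r))
\end{equation}
for all $x$ and all $r>0$. This applies in particular if
$(1-\eps)\omega_nr^n\le\sm(B_x(r))\le\omega_nr^n$ for all $x$ and $r$.
\end{theorem}

\begin{theorem}\label{t:sphere}{\rm[Sphere theorem]}
There is $\eps=\eps(n,\Lambda)>0$ such that a $\Lambda$-elliptic $\CD(n-1,n)$
space with $\Theta\le1$ almost everywhere and
$\sm(M)\ge(1-\eps)\operatorname{Vol}(\mathbb S^n)$ is homeomorphic to
$\mathbb S^n$.
\end{theorem}

\subsubsection{Local regularity}

\begin{theorem}\label{t:loc}{\rm[$\eps$-regularity]}
For $\beta\in(0,1)$ there are $\eps,C>0$, depending only on $n,\Lambda,\beta$,
with the following property. Let $(M,\sd,\sm)$ be a $\Lambda$-elliptic $\CD(K,N)$
space with $KR^2\ge-\eps$ and $n\le N\le n+\eps$. Assume \eqref{pinch} for all
$x\in B_{x_0}(R)$ and $r\le R$. Then for each $r\le\eps R$ there is a
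homeomorphism $f$ from the open unit ball of $\R^n$ onto an open set $U\subset M$
such that $B_{x_0}(r)\subset U\subset B_{x_0}(Cr)$ and
\begin{equation}\label{holder}
C^{-1}r\,|u-v|^{1/\beta}\le\sd(f(u),f(v))\le Cr\,|u-v|^\beta .
\end{equation}
\end{theorem}

\begin{corollary}\label{c:dense}{\rm[Non-collapsed spaces]}
Let $(M,\sd,\sm)$ be a $\Lambda$-elliptic $\CD(K,n)$ space, $K\in\R$, with
$\sm=\mathcal H^n$, or more generally with $\Theta<\infty$ everywhere. Then an
open dense subset of $M$ is a topological $n$-manifold with bi-H\"older charts.
\end{corollary}

\begin{remark}
(a) If $\sm=\mathcal H^n$, then $\Theta\le1$ almost everywhere by the upper
density theorem for Hausdorff measures. This bound cannot be dropped from Theorem
\ref{t:GN}. Indeed, $\R^n/\{\pm1\}$ with the image of the Lebesgue measure has
density $1$ at its vertex and satisfies all four inequalities with constant
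$\mathcal C_*$, but it is not a manifold if $n\ge3$.

(b) The proof has two parts. In \S\ref{s:ext} we study the spaces of exactly
maximal volume, using a Harnack inequality for sums and differences of distance
functions in place of the splitting theorem. This identifies them up to
bi-Lipschitz equivalence. The Reifenberg theorem of \cite{CC} needs almost
isometric charts, so in \S\ref{s:reif} we prove a Reifenberg theorem whose models
are arbitrary bi-Lipschitz copies of $\R^n$.

(c) The number $\eps$ comes from compactness and is not explicit. We do not
decide whether it can be chosen independently of $\Lambda$, or whether \eqref{E},
which excludes for instance the $\ell^p$-norms with $p\ne2$, can be removed. Nor
do we claim that the space in Theorem \ref{t:GN} (ii) is isometric to a normed
space.
\end{remark}

\noindent{\bf Notations.} Balls are open, $\B$ is the unit ball of $\R^n$,
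$N_\tau(A)$ is the open $\tau$-neighbourhood of $A$, and $\sd_p=\sd(p,\cdot)$.
Geodesics are minimizing and have constant speed. The positive constants $c,C$
may change from line to line. From now on the letters $p,q,\alpha,\gamma$ no
longer denote exponents.

\section{Spaces of maximal volume}\label{s:ext}

We use the following standard facts. A $\CD(K,N)$ space with $N<\infty$ is proper
and geodesic, its spheres are negligible, and it satisfies the Bishop--Gromov
inequality \cite{St}. It satisfies Ohta's measure contraction property
$\mathsf{MCP}(K,N)$ \cite{Oh1,R2}, recalled in Lemma \ref{l:plan}. If $K\ge0$, it
is doubling and supports a $(1,1)$-Poincar\'e inequality with constants depending
only on $N$ \cite{R1}.

After normalization of the measures, a sequence of pointed $\CD(K_j,N_j)$ spaces
with $(K_j,N_j)\to(K,N)$ subconverges in the pointed measured Gromov--Hausdorff
sense to a $\CD(K,N)$ space \cite{St,Vi,GMS}. The Cheeger energies then
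Mosco-converge \cite[Theorem 6.8]{GMS}: they are lower semicontinuous along
$L^2$-weakly convergent sequences, and each function on the limit is an
$L^2$-strong limit with convergence of the energies. Hence
\emph{$\Lambda$-ellipticity passes to the limit}. For the upper bound in
\eqref{E} one takes such recovery sequences for $f$ and $g$, and for the lower
bound one takes them for $f+g$ and $f-g$.

Let $\kappa\in\{0,1\}$. Put $s(r)=r$, $R_\kappa=\infty$ if $\kappa=0$, and
$s(r)=\sin r$, $R_\kappa=\pi$ if $\kappa=1$. Let $h=(n-1)s'/s$. We call
$(X,\sd,\sm)$ \emph{$\kappa$-extremal} if it is a $\Lambda$-elliptic
$\CD((n-1)\kappa,n)$ space and
\[
\sm(B_x(r))=n\omega_n\int_0^rs(t)^{n-1}dt\qquad\text{for all }x\in X,\ r<R_\kappa .
\]
In this section $X$ is $\kappa$-extremal, and constants depend only on $n$ and
$\Lambda$ unless stated otherwise.

\begin{theorem}\label{t:ext}
\begin{itemize}
\item[(i)] Two points of $X$ at distance $\ell\in(0,R_\kappa)$ are joined by a
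unique geodesic. It extends uniquely beyond either endpoint to a geodesic of any
length in $(\ell,R_\kappa)$.
\item[(ii)] If $\kappa=0$, then $X$ is $L(n,\Lambda)$-bi-Lipschitz equivalent to
$\R^n$.
\end{itemize}
\end{theorem}

\subsection{Distance functions and a Harnack inequality}

By Cheeger \cite{Ch}, almost all of $X$ is partitioned into countably many Borel
sets $U$, each equipped with a Lipschitz map $\phi:X\to\R^k$, such that every
Lipschitz $f$ has at almost every $x\in U$ a unique differential
$Df(x)\in(\R^k)^*$:
\[
f(y)-f(x)=Df(x)\big(\phi(y)-\phi(x)\big)+o(\sd(x,y)).
\]
For almost every $x$, the formula $|\alpha|_x=|\nabla(\alpha\circ\phi)|(x)$
defines a norm, and $|Df(x)|_x=|\nabla f|(x)$ is the minimal weak upper gradient
of $f$. Let $\|\cdot\|_x$ be the dual norm on $\R^k$. Since $X$ is geodesic,
$|D\sd_z(x)|_x=1$ whenever $x\ne z$ and the differential exists.

Condition \eqref{E} localizes. Put
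$Q(\alpha,\beta)=|\alpha+\beta|^2+|\alpha-\beta|^2-2|\alpha|^2$. Let $f,g,\chi$ be
compactly supported Lipschitz functions and
$g_j=\chi\operatorname{dist}(g,j^{-1}\mathbb Z)$. Then $Dg_j=\pm\chi Dg+O(1/j)$
almost everywhere, and $Q$ is even in $\beta$. Applying \eqref{E} to $f,g_j$ and
letting $j\to\infty$, we get
\[
\frac2\Lambda\int\chi^2|Dg|^2d\sm\le\int Q(Df,\chi Dg)\,d\sm
\le2\Lambda\int\chi^2|Dg|^2d\sm .
\]
Let $\chi$ approximate an indicator function, and let $f,g$ be locally rational
linear combinations of the components of $\phi$. It follows that at almost every
point, $2\Lambda^{-1}|\beta|^2\le Q(\alpha,\beta)\le2\Lambda|\beta|^2$ for all
$\alpha,\beta$. At such a point $\frac12|\cdot|^2$ is differentiable, and its
derivative $J:(\R^k)^*\to\R^k$ is odd and satisfies
\begin{equation}\label{breg}
\frac1{2\Lambda}|\beta-\alpha|^2\le
\frac12|\beta|^2-\frac12|\alpha|^2-(\beta-\alpha)(J\alpha)
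\le\frac\Lambda2|\beta-\alpha|^2 .
\end{equation}
By elementary convex analysis this gives
\begin{equation}\label{mono}
(\alpha-\beta)(J\alpha-J\beta)\ge\Lambda^{-1}|\alpha-\beta|^2,\qquad
\|J\alpha-J\beta\|\le\Lambda|\alpha-\beta| .
\end{equation}
The norm $\|\cdot\|$ is strictly convex, and for $|\alpha|=1$ the vector $J\alpha$
is the only $v$ with $\|v\|\le1$ and $\alpha(v)=1$. We write $V_p=J(D\sd_p)$.

\begin{lemma}\label{l:plan}
Let $p\in X$ and $R<R_\kappa$. For a geodesic $\gamma:[0,1]\to X$ of length $\ell$
put $e_t(\gamma)=\gamma_t$ and $w_t(\gamma)=t\,(s(t\ell)/s(\ell))^{n-1}\ge t^n$.
\begin{itemize}
\item[(i)] There is a measure $\Pi$ on the geodesics issuing from $p$ such that
$(e_t)_\#(w_t\Pi)=\sm|_{B_p(tR)}$ for all $t\in(0,1]$.
\item[(ii)] Every geodesic of length $\ell\in(0,R_\kappa)$ extends to a geodesic
of any length in $(\ell,R_\kappa)$.
\item[(iii)] If $\varphi$ is Lipschitz with compact support in
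$\{0<\sd_p<R_\kappa\}$, then
\begin{equation}\label{lap}
\int D\varphi(V_p)\,d\sm=-\int\varphi\,h(\sd_p)\,d\sm .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(i) The measure contraction property provides $\Pi$ with
$(e_1)_\#\Pi=\sm|_{B_p(R)}$ and $(e_t)_\#(w_t\Pi)\le\sm$. The latter measure is
concentrated on $B_p(tR)$ and has mass
$n\omega_n\int_0^Rt\,s(t\ell)^{n-1}d\ell=\sm(B_p(tR))$. So equality holds.

(ii) Let the geodesic run from $p$ to $y$, and let $\ell<\ell'<R<R_\kappa$ and
$t=\ell/\ell'$. By (i), the compact set $e_t(\operatorname{supp}\Pi)$ contains
$B_p(tR)$, and hence $y$. Thus some geodesic of length $\ell'$ from $p$ passes
through $y$. Replace its initial part by the given geodesic.

(iii) Choose $R$ such that $\operatorname{supp}\varphi\subset B_p(tR)$ for $t$ near
$1$. For almost all $(t,\gamma)$, the derivative $(\varphi\circ\gamma)'(t)$ exists
and $\varphi,\sd_p$ are differentiable at $\gamma_t$. Then
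\[
\ell+a\,(\varphi\circ\gamma)'(t)\le\ell\,|D\sd_p+aD\varphi|(\gamma_t)
\qquad\text{for all }a\in\R,
\]
with equality at $a=0$. Hence
$(\varphi\circ\gamma)'(t)=\ell\,D\varphi(V_p)(\gamma_t)$. Differentiating the
identity $\int\varphi(\gamma_t)w_t\,d\Pi=\int\varphi\,d\sm$ in $t$ and using (i),
we obtain
\[
\int\big[\sd_p\,D\varphi(V_p)+\varphi\,(1+\sd_p\,h(\sd_p))\big]\,d\sm=0 .
\]
Now replace $\varphi$ by $\varphi/\sd_p$.
\end{proof}

\begin{lemma}\label{l:harnack}
There are constants $C_0,C$ with the following property. Let
$u=\sd_a\pm\sd_b+\mathrm{const}$ be non-negative. Suppose that on $B_x(C_0r)$ we
have $0<\sd_a,\sd_b<R_\kappa$ and $|h(\sd_a)\pm h(\sd_b)|\le F$, with the same
sign as in $u$. Then
\[
\sup_{B_x(r)}u+r\Big(\frac1{\sm(B_x(r))}\int_{B_x(r)}|Du|^2d\sm\Big)^{1/2}
\le C\big(u(x)+Fr^2\big).
\]
\end{lemma}

\begin{proof}
We may assume $F>0$. Let $v=u+Fr^2$ and
$Z=V_a\pm V_b=J(D\sd_a)-J(\mp D\sd_b)$. By \eqref{mono} and \eqref{lap},
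\[
Dv(Z)\ge\Lambda^{-1}|Dv|^2,\qquad\|Z\|\le\Lambda|Dv|,\qquad
\Big|\int D\varphi(Z)\,d\sm\Big|\le r^{-2}\int|\varphi|\,v\,d\sm
\]
for Lipschitz $\varphi$ supported in $B_x(C_0r)$. Take $\varphi=\chi^2v^t$, where
$\chi$ is a cut-off function and $t\ne0$. Young's inequality gives
\begin{equation}\label{cacc}
\int\chi^2v^{t-1}|Dv|^2d\sm\le
C(1+t^{-2})\int\big(|D\chi|^2+r^{-2}\chi^2\big)v^{t+1}d\sm .
\end{equation}
These are the inequalities used by Moser's iteration on a doubling space with a
Poincar\'e inequality; see \cite[Chapter 8]{BB}. Namely, together with the Sobolev
inequality they bound $\sup v$ and $\sup v^{-1}$ by the $L^\sigma$-means of $v$ and
$v^{-1}$ on a larger ball, for any $\sigma>0$. The case $t=-1$ bounds $\log v$ in
BMO, so the product of the two means is bounded for small $\sigma$, by the
John--Nirenberg lemma. Hence $\sup_{B_x(2r)}v\le Cv(x)$. The gradient bound
follows from \eqref{cacc} with $t=1$.
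\end{proof}

\subsection{The logarithm at a regular point}

If $z\neq p$ and $\sd_z$ is differentiable at $p$, define
\[
\log_pz=-\sd(p,z)\,V_z(p)\in\R^k .
\]

\begin{lemma}\label{l:reg}
Almost every $p\in X$ is \emph{regular}, in the following sense: \eqref{breg}
holds at $p$, the vector $\log_pz$ is defined for almost all $z$, and
\begin{equation}\label{iso}
\sup_{y,y'\in B_p(r)}\big|\,\sd(y,y')-\|\phi(y)-\phi(y')\|_p\big|=o(r)
\qquad(r\to0).
\end{equation}
At a regular point $p$ the following hold.
\begin{itemize}
\item[(i)] If $\log_pz$ is defined and $\gamma:[0,1]\to X$ is a geodesic from $p$
to $z$, then $(\phi(\gamma_t)-\phi(p))/t\to\log_pz$ as $t\to0$.
\item[(ii)] $\sm\{z:\|\log_pz-v\|_p<r\}\le Cr^n$ for all $v\in\R^k$ and $r>0$.
\item[(iii)] Every tangent cone at $p$ is an $n$-dimensional normed space.
\end{itemize}
\end{lemma}

\begin{proof}
{\sc Step 1.} The differential $D\sd_z(p)$ is jointly measurable in $(z,p)$. By
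Fubini's theorem, almost every $p$ has the first two properties. Fix such a $p$
and assume $\phi(p)=0$. By the definition of $|\cdot|_p$ and the compactness of
its unit sphere, $\|\phi(y)\|_p\le(1+o(1))\,\sd(p,y)$ as $y\to p$. In (i), the
vectors $-\phi(\gamma_t)/\sd(p,\gamma_t)$ thus have norm at most $1+o(1)$, and
their pairing with $D\sd_z(p)$ tends to $1$. So they converge to $V_z(p)$, which
proves (i).

{\sc Step 2.} We claim that
\begin{equation}\label{ratio}
\|\phi(y)-\phi(p)\|_p/\sd(p,y)\to1\qquad\text{as }y\to p .
\end{equation}
Let $\eta\in(0,1)$ and $r=\sd(p,y)$, and take $\Pi$ from Lemma \ref{l:plan} with
$R=1$. The geodesics with $\gamma_{2r}\in B_y(\eta r)$ have $\Pi$-measure at least
$c\eta^n$. By (i), $\|\phi(\gamma_t)\|_p/\sd(p,\gamma_t)\to1$ in $\Pi$-measure. So
for small $r$ there is $y'\in B_y(\eta r)$ with
$\|\phi(y')\|_p\ge(1-\eta)\,\sd(p,y')$. As $\phi$ is Lipschitz and $\eta$ is
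arbitrary, \eqref{ratio} follows.

By the theorems of Egorov and Lusin, almost all of a chart is covered by compact
sets $E$ on which \eqref{ratio} is uniform in $p$ and $p\mapsto\|\cdot\|_p$ is
continuous. If $p$ is a density point of $E$, each point of $B_p(r)$ is within
$o(r)$ of $E$. This gives \eqref{iso}.

{\sc Step 3.} Fix $R<R_\kappa$ and the corresponding $\Pi$. By \eqref{iso}, the
set $A_t=\{y\in B_p(tR):\|\phi(y)-tv\|_p<tr\}$ has diameter at most $3tr$ for small
$t$. Hence $\Pi\{\gamma_t\in A_t\}\le t^{-n}\sm(A_t)\le Cr^n$. Now (ii) follows
from (i) and Fatou's lemma, on letting $t\to0$ and then $R\to R_\kappa$.

By \eqref{iso}, a tangent cone at $p$ embeds isometrically in the strictly convex
space $(\R^k,\|\cdot\|_p)$. By Lemma \ref{l:plan} (ii) it contains a geodesic line
through any two of its points, so its image is an affine subspace. It carries a
measure for which all $r$-balls have mass $\omega_nr^n$, so its dimension is $n$.
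\end{proof}

Let $x$ be regular, $|\alpha|_x=1$, and let $I\subset[0,1]$ be an interval of
length $|I|\ge\delta>0$. Then
\begin{equation}\label{sector}
\sm\{z:\ \sd(x,z)\in I,\ |D\sd_z(x)-\alpha|_x\le\delta\}\le C|I|\,\delta^{n-1}.
\end{equation}
Indeed, by \eqref{mono}, $\log_x$ maps this set to within distance $\Lambda\delta$
of a segment of length $|I|$. The image is thus covered by $C|I|/\delta$ balls of
radius $C\delta$, and Lemma \ref{l:reg} (ii) applies.

\subsection{Uniqueness of geodesics}

The idea that branching makes transported sets overlap, against the contraction
of measure, appears in \cite{RS,CH,KK}. Here we apply it to thin tubes around
individual geodesics, whose cross-sections are controlled by \eqref{sector}.

\begin{proof}[Proof of Theorem \ref{t:ext} {\rm(i)}]
Let $z\ne z'$ with $\sd(p,z)=\sd(p,z')=\ell\le\frac12$, and put
\[
e=\sd_p+\sd_z-\ell,\qquad e'=\sd_p+\sd_{z'}-\ell .
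\]
We claim that $p$ is the only common zero of $e$ and $e'$. Let $T$ be the maximum
of $\sd_p$ on $\{e=e'=0\}$. Then $T<\ell$. Suppose that $T>0$. Fix
$0<\eta<\frac1{10}\min\{T,\ell-T\}$, and let $\delta$ be small in terms of $\eta$.
Constants may now depend on $T$ and $\ell$, but not on $\eta$ or $\delta$.

{\sc Step 1} (\emph{Volume of a tube}). For $A\ge1$ let
$Y=\{e\le A\delta^2,\ |\sd_p-T|\le3\eta\}$. We show that
\begin{equation}\label{tube}
\sm(Y)\le C_A\,\eta\,\delta^{n-1}.
\end{equation}
For $y\in Y$, the function $u=\sd_y-\sd_z+\sd(y,z)$ is non-negative and
$u(p)=e(y)\le A\delta^2$. By Lemma \ref{l:harnack}, the mean of
$|D\sd_y-D\sd_z|^2$ over $B_p(\delta)$ is at most $C_A\delta^2$. By Chebyshev's
inequality,
\[
|D\sd_y(x)-D\sd_z(x)|_x\le C_A\delta
\]
for at least half of the points $x\in B_p(\delta)$, in the sense of measure. By
Fubini's theorem there is a regular $x\in B_p(\delta)$ for which this inequality
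holds for at least half of the points $y\in Y$. Since $|\sd(x,y)-T|\le4\eta$ on
$Y$, \eqref{sector} yields \eqref{tube}.

{\sc Step 2} (\emph{Flux through its side}). Let $S=\{|\sd_p-T|\le2\eta\}$ and take
a maximal $\delta$-separated subset $\{y_i\}$ of $S\cap\{e\le\delta^2\}$. By Lemma
\ref{l:harnack}, each $B_{y_i}(\delta)$ lies in $Y$ for a fixed $A$, and
$\int_{B_{y_i}(\delta)}|De|^2d\sm\le C\delta^{n+2}$. By \eqref{tube} there are at
most $C\eta/\delta$ points $y_i$. Moreover, \eqref{breg} with $\alpha=D\sd_p$ and
$\beta=-D\sd_z$ gives
\[
0\le De(V_p)\le\tfrac\Lambda2|De|^2 .
\]
Therefore $\chi=(1-e/\delta^2)_+$ satisfies
\begin{equation}\label{flux}
\int_S|D\chi(V_p)|\,d\sm\le\frac C{\delta^2}\int_{S\cap\{e\le\delta^2\}}|De|^2d\sm
\le C\eta\,\delta^{n-1}.
\end{equation}
The same holds for $\chi'=(1-e'/\delta^2)_+$.

{\sc Step 3} (\emph{Two tubes cannot separate}). Put $\zeta=\chi\chi'$ and
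$\psi=\min\{1,(\sd_p-T+2\eta)_+/\eta\}$. By the definition of $T$, $\zeta$ vanishes
on $\{\sd_p\ge T+\eta\}$ if $\delta$ is small. So $\psi\zeta$ is supported in $S$,
where $h(\sd_p)\ge0$. By \eqref{lap} and \eqref{flux},
\[
\frac1\eta\int_{\{T-2\eta<\sd_p<T-\eta\}}\zeta\,d\sm
\le\int_S|D\zeta(V_p)|\,d\sm\le C\eta\,\delta^{n-1}.
\]
On the other hand, $e$ and $e'$ vanish on a geodesic of length $T$ issuing from
$p$. By Lemma \ref{l:harnack}, $\zeta\ge\frac14$ on the balls of radius $c\delta$
centred on the part of this geodesic in $S$. Hence the left-hand side is at least
$c\delta^{n-1}$. For small $\eta$ this is a contradiction, and the claim is proved.

{\sc Step 4.} Suppose that two unit speed geodesics agree on a non-degenerate
initial interval and later differ. Taking $p$ shortly before the end of the
maximal such interval, and $z,z'$ shortly after it, we contradict the claim. So
the extensions in Lemma \ref{l:plan} (ii) are unique. Finally, given two geodesics
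from $x$ to $y$ of length less than $R_\kappa$, extend one of them beyond $y$ to a
point $w$. Both then give geodesics from $w$ to $x$ with a common initial segment,
so they coincide.
\end{proof}

\subsection{The bi-Lipschitz parametrization}

\begin{proof}[Proof of Theorem \ref{t:ext} {\rm(ii)}]
Fix a regular point $p$. For $t>0$ let $\sigma_t(x)$ be the point at distance
$t\,\sd(p,x)$ from $p$ on the ray from $p$ through $x$, and $\sigma_t(p)=p$. By part
(i) and properness, $\sigma_t$ is a homeomorphism of $X$ with inverse
$\sigma_{1/t}$. By Lemma \ref{l:plan} (i), $(\sigma_t)_\#\sm=t^{-n}\sm$.

{\sc Step 1} (\emph{$\log_p$ is Lipschitz}). Let $\log_p$ be defined at $x\neq x'$.
Put $\ell=\sd(p,x)$, $r=\sd(x,x')$, $\alpha=D\sd_x(p)$ and $\alpha'=D\sd_{x'}(p)$.
We show that $\|\log_px-\log_px'\|_p\le Cr$. This is clear if $r\ge\ell/(8C_0)$,
because $\|\log_p\|_p=\sd_p$. Otherwise let $\gamma$ be the unit speed geodesic
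from $p$ to $x$, and for small $t>0$ consider
\[
u_t=\sd_{\gamma(t)}-\sd_p+t\ge0 .
\]
We have $u_t(x)=0$, and $|h(\sd_{\gamma(t)})-h(\sd_p)|\le Ct/\ell^2$ on
$B_x(2C_0r)$. Lemma \ref{l:harnack} gives $u_t(x')\le Ctr^2/\ell^2$. By Lemma
\ref{l:reg} (i),
\[
\frac{u_t(x')}t=1+\frac{\sd_{x'}(\gamma(t))-\sd_{x'}(p)}t
\longrightarrow1-\alpha'(J\alpha)\qquad(t\to0),
\]
and the limit is at least $|\alpha-\alpha'|^2/(2\Lambda)$ by \eqref{breg}. Thus
$|\alpha-\alpha'|\le Cr/\ell$, and the assertion follows from \eqref{mono}.

We extend $\log_p$ to $X$ by continuity. For each $t>0$, Lemma \ref{l:reg} (i)
gives
\begin{equation}\label{hom}
\log_p\circ\,\sigma_t=t\log_p
\end{equation}
almost everywhere, and hence everywhere.

{\sc Step 2} (\emph{The lower bound}). Let $x,y$ belong to the original, dense,
domain of $\log_p$, and put $a=\|\log_px-\log_py\|_p$. By \eqref{iso} and Lemma
\ref{l:reg} (i), $\sd(\sigma_tx,\sigma_ty)=ta+o(t)$. Join $\sigma_tx$ to
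$\sigma_ty$ by a geodesic and apply $\sigma_{1/t}$. We get a curve $\Gamma$ from
$x$ to $y$. Let $C_1$ be the Lipschitz bound from Step 1 and fix $r>C_1a$. By
\eqref{hom}, for small $t$ the set $\log_p\Gamma$ lies in the ball of radius $r$
about $\log_px$. So $\log_pN_r(\Gamma)$ lies in a ball of radius $(1+C_1)r$, and
$\sm(N_r(\Gamma))\le Cr^n$ by Lemma \ref{l:reg} (ii). But $N_r(\Gamma)$ contains at
least $\sd(x,y)/(2r)$ disjoint balls of radius $r$. Hence $\sd(x,y)\le Cr$, and
letting $r\downarrow C_1a$ we see that $\log_p$ is a $C$-bi-Lipschitz embedding.

{\sc Step 3.} By \eqref{hom}, the bijections $\sigma_t:(X,\sd)\to(X,\sd/t)$ are
$C$-bi-Lipschitz and fix $p$. As $t\to0$ they subconverge to a $C$-bi-Lipschitz
bijection from $X$ onto a tangent cone at $p$. Lemma \ref{l:reg} (iii) and John's
theorem complete the proof.
\end{proof}

\section{A Reifenberg theorem with bi-Lipschitz models}\label{s:reif}

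No measure or curvature is involved in this section. A metric space $(X,\sd)$ is
\emph{$(L,\eps)$-flat at $x$ at scale $1$} if there is a map $\iota:20L\B\to X$,
not necessarily continuous, such that $\iota(0)=x$,
\[
L^{-1}|u-v|-\eps\le\sd(\iota(u),\iota(v))\le L|u-v|+\eps ,
\]
and every point of $B_x(10)$ is within $\eps$ of a point of the image. Flatness at
scale $r$ refers to the metric $\sd/r$.

\begin{theorem}\label{t:reif}
Given $n$, $L\ge1$ and $\beta\in(0,1)$, there are $\eps,C>0$ with the following
property. Let $X$ be a complete geodesic space which is $(L,\eps)$-flat at all
points of $B_{x_0}(10r)$ at all scales at most $r$. Then there is a homeomorphism
$f$ from $\B$ onto an open set $U$ such that
$B_{x_0}(r/2L^2)\subset U\subset B_{x_0}(3r)$ and \eqref{holder} holds.
\end{theorem}

As in \cite[Appendix 1]{CC}, we approximate $X$ at each scale by a manifold and
compare consecutive approximations. Our transition maps are close to each other
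only in $C^0$, so they cannot be glued by averaging. We use instead Sullivan's
deformation theorem \cite{Su}, in the quantitative form of Tukia and V\"ais\"al\"a
\cite[\S3]{TV}; see also \cite{Lu}. Gluing by a deformation theorem goes back to
Cheeger and Kister \cite{CK}.

\medskip
\noindent{\bf Theorem B.} \emph{Let $U\subset\R^n$ be open, $Q\subset U$ compact
and $L\ge1$. There is $L'=L'(U,Q,L)$, and for each $\eta>0$ there is $\delta>0$,
such that every $L$-bi-Lipschitz embedding $g:U\to\R^n$ with
$\sup|g-\mathrm{id}|\le\delta$ agrees on $Q$ with an $L'$-bi-Lipschitz
homeomorphism $G$ of $\R^n$ satisfying $\sup|G-\mathrm{id}|\le\eta$.}
\medskip

(The theorem is usually stated as a deformation of $g$ to an embedding $g_1$ which
is the identity on $Q$ and equals $g$ outside a compact subset of $U$. Take
$G=g\circ g_1^{-1}$, extended by the identity.) If $Q$ is an arbitrary subset of
$\B$ and $U=N_c(Q)$ with $c$ fixed, then $L'$ and $\delta$ can be chosen
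independently of $Q$. Indeed, replace $Q$ by the union of the closed cubes which
meet it, in a fixed grid of cubes of diameter $c/3$, and $U$ by the
$c/3$-neighbourhood of this union. Only finitely many pairs arise.

\subsection{Manifold approximations at one scale}

An \emph{$(L,\delta)$-model over} $\Omega\subset X$ consists of a set $W$, a
symmetric function $\rho:W\times W\to[0,\infty)$ vanishing exactly on the diagonal,
and a map $\pi:W\to X$, such that:
\begin{itemize}
\item[(M1)] $L^{-1}\rho(w,w')-\delta\le\sd(\pi w,\pi w')\le L\rho(w,w')+\delta$ for
all $w,w'\in W$;
\item[(M2)] for each $x\in\Omega$ there is an $L$-bi-Lipschitz map
$\varphi:\B\to(W,\rho)$, a \emph{chart at $x$}, with
$\sd(\pi\varphi(0),x)\le\delta$ and $\pi^{-1}(B_x(1/L))\subset\varphi(\B)$.
\end{itemize}
No triangle inequality is required of $\rho$, and none will be used. We say that
$w$ lies \emph{over} $A$ if $\pi w\in A$. If $0<t\le1$ and $\delta\le t/(4L^2)$,
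then (M1) and (M2) give
\begin{equation}\label{small}
\pi^{-1}\big(B_x(t/2L^2)\big)\subset\varphi(t\B)
\subset\pi^{-1}\big(B_x(2L^2t)\big).
\end{equation}
For small $\eps$, the map $\iota$ in the definition of flatness makes the Euclidean
ball $20L\B$ a $(2L,\eps)$-model over $B_x(9)$, with translations as charts.

In the next two proofs, constants depend only on $n$, $L$ and $\tau$. The symbol
$o(1)$ denotes a quantity which tends to zero with $\delta$, respectively $\eps$,
uniformly in all other data.

\begin{lemma}\label{l:comp}{\rm[Comparison]}
Given $n$, $L$ and $\tau\in(0,1]$, there is $L'$ such that the following holds for
small $\delta$. If $(W,\rho,\pi)$ and $(W',\rho',\pi')$ are $(L,\delta)$-models
over $N_\tau(A)$, then there is an $L'$-bi-Lipschitz map $F:\pi^{-1}(A)\to W'$ with
$\sup\sd(\pi'F,\pi)=o(1)$.
\end{lemma}

\begin{proof}
{\sc Step 1} (\emph{Local maps}). Put $t=\tau/(4L^4)$ and $a=t/(100L^2)$. Let
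$\{x_i\}$ be a maximal $a$-separated subset of $A$, and let $\varphi_i,\varphi_i'$
be charts of $W,W'$ at $x_i$. By \eqref{small}, the points of $W$ over
$B_{x_i}(20a)$ lie in $\varphi_i(\frac t2\B)$. In particular $B_{x_i}(20a)$
contains a bounded number of the points $x_l$. So we can colour the indices by
$1,\dots,m$, with $m$ a constant, so that points of equal colour are at least $20a$
apart.

For $u\in t\B$, the point $\pi\varphi_i(u)$ lies in $B_{x_i}(\tau/2L^2)$. By (M2)
it is within $\delta$ of $\pi'\varphi_i'(u')$ for some $u'\in\B$. The map
$u\mapsto u'$ is $L^4$-bi-Lipschitz up to an additive error $O(\delta)$, and
$|u'|\le\frac14+O(\delta)$. By an Arzel\`a--Ascoli argument it is $o(1)$-close to an
$L^4$-bi-Lipschitz embedding $b_i:t\B\to\B$. Thus
$\sd(\pi'\varphi_i'b_i,\pi\varphi_i)=o(1)$. By invariance of domain, $b_i(t\B)$
contains the $t/(2L^4)$-neighbourhood of $b_i(\frac t2\B)$.

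{\sc Step 2} (\emph{Gluing}). Let $a_j=(2-j/m)a$, and let $A_j$ be the union of the
balls $B_{x_i}(a_j)$ of colour at most $j$. Then $A_0=\emptyset$ and
$A_m\supset A$. We construct inductively $C$-bi-Lipschitz maps
$F_j:\pi^{-1}(A_j)\to W'$ with $\sd(\pi'F_j,\pi)=o(1)$.

Given $F_j$, let $A_j^-$ be the union of the balls $B_{x_i}(a_{j+1})$ of colour at
most $j$. For $i$ of colour $j+1$ put
\[
Q_i=\varphi_i^{-1}\pi^{-1}\big(A_j^-\cap B_{x_i}(4a)\big).
\]
For a small constant $c$, the set $\varphi_i(N_c(Q_i))$ lies over
$A_j\cap B_{x_i}(5a)$. On $N_c(Q_i)\subset\frac t2\B$ the map
$(\varphi_i')^{-1}F_j\varphi_i$ is therefore defined and $o(1)$-close to $b_i$.
Hence
\[
g_i=b_i^{-1}(\varphi_i')^{-1}F_j\,\varphi_i
\]
is defined there, is $C$-bi-Lipschitz, and is $o(1)$-close to the identity. Theorem
B gives a $C$-bi-Lipschitz homeomorphism $G_i$ of $\R^n$, $o(1)$-close to the
identity, with $G_i=g_i$ on $Q_i$. The map
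$\Phi_i=\varphi_i'b_iG_i\varphi_i^{-1}$ is defined and $C$-bi-Lipschitz over
$B_{x_i}(4a)$, satisfies $\sd(\pi'\Phi_i,\pi)=o(1)$, and agrees with $F_j$ over
$A_j^-\cap B_{x_i}(4a)$.

Define $F_{j+1}=F_j$ over $A_j^-$, and $F_{j+1}=\Phi_i$ over $B_{x_i}(a_{j+1})$ for
$i$ of colour $j+1$. If $\sd(\pi w,\pi w')\le a$, then $F_{j+1}$ is given at both
$w$ and $w'$ by $F_j$ or by one $\Phi_i$, so the bi-Lipschitz bounds hold for this
pair. If $\sd(\pi w,\pi w')>a$, they follow from (M1) and
$\sd(\pi'F_{j+1},\pi)=o(1)$.
\end{proof}

\begin{lemma}\label{l:exist}{\rm[Existence]}
Given $n$ and $L$, there is $L_1\ge2L$ such that the following holds for small
$\eps$. If $X$ is $(L,\eps)$-flat at scale $1$ at all points of $\Omega$, then there
is an $(L_1,o(1))$-model over $\Omega$.
\end{lemma}

\begin{proof}
Take a maximal $1$-separated set $\{x_i\}\subset\Omega$, with flatness maps
$\iota_i$. Colour it by $1,\dots,m$, with $m$ a constant, so that points of equal
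colour are at least $9$ apart. Let $\Omega_j$ be the union of the balls
$B_{x_i}(2-j/m)$ of colour at most $j$. Then $\Omega_m\supset\Omega$. Starting from
the empty model, we construct inductively a $(C,o(1))$-model over $\Omega_j$.

{\sc Step 1} (\emph{Attaching Euclidean pieces}). Let $(W,\rho,\pi)$ be such a model
over $\Omega_j$. Let $\Omega'$ and $\Omega^-$ be obtained from $\Omega_j$ by
decreasing the radii by $\frac1{2m}$ and $\frac1m$ respectively, and put
$P=\pi^{-1}(\Omega')$. For $i$ of colour $j+1$ put
\[
P_i=P\cap\pi^{-1}(B_{x_i}(4)),\qquad D_i=\iota_i^{-1}(B_{x_i}(3)).
\]
Lemma \ref{l:comp} gives a $C$-bi-Lipschitz map $g_i:P_i\to20L\B$ with
$\sd(\iota_ig_i,\pi)=o(1)$. Let $W^+$ be the disjoint union of $P$ and the sets
$D_i\setminus g_i(P_i)$. Let $\pi^+$ equal $\pi$ on $P$ and $\iota_i$ on
$D_i\setminus g_i(P_i)$.

The sets $E_i=(\pi^+)^{-1}(B_{x_i}(4))=P_i\sqcup(D_i\setminus g_i(P_i))$ are
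pairwise disjoint. By means of $g_i$ we identify $E_i$ with
$g_i(P_i)\cup D_i\subset\R^n$, and then $\sd(\pi^+,\iota_i)=o(1)$ on $E_i$. Define
$\rho^+(w,w')$ to be the Euclidean distance if $w,w'$ lie in the same $E_i$. For
other pairs let it be $\rho(w,w')$ if $w,w'\in P$, and $\sd(\pi^+w,\pi^+w')$ if not.
In the last case one point lies over some $B_{x_i}(3)$ and the other does not lie
over $B_{x_i}(4)$, so $\rho^+\ge1$. Property (M1) holds in all three cases, and
$\rho^+$ is comparable to $\rho$ on $P$.

{\sc Step 2} (\emph{Charts}). Let $x\in\Omega_{j+1}$. It suffices to find a chart
defined on a Euclidean ball of radius at least $c$, and then to rescale it.

Suppose that $x\in B_{x_i}(2)$ with $i$ of colour $j+1$. Choose $u_0$ with
$\sd(\iota_i(u_0),x)\le\eps$. The ball $u_0+\frac1{2L}\B$ lies in $D_i\subset E_i$,
and it contains all points of $W^+$ over $B_x(c)$ if $c$ is small. Its inclusion is
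the required chart.

Otherwise $x\in\Omega^-$. Take a chart $\varphi$ of $W$ at $x$ and a small constant
$t$ such that $\varphi(t\B)$ lies over $B_x(\frac1{2m})$, and hence in $P$. By
\eqref{small}, $\varphi(t\B)$ contains all points of $P$ over $B_x(c)$ for small
$c$. It remains to see that no $u\in D_i\setminus g_i(P_i)$ lies over $B_x(c)$. If
one did, then $\sd(x,x_i)<3+c$, so $\varphi(t\B)\subset P_i$. By invariance of
domain, $g_i\varphi(t\B)$ contains the ball of radius $t/C$ about $g_i\varphi(0)$,
whereas $|u-g_i\varphi(0)|\le Lc+o(1)$. For small $c$ we would get
$u\in g_i(P_i)$, a contradiction.
\end{proof}

\subsection{Iteration over the scales}

\begin{proof}[Proof of Theorem \ref{t:reif}]
Assume $r=1$. Let $L_1$ be given by Lemma \ref{l:exist}, and let $A\geq1$ be the
constant $L'$ of Lemma \ref{l:comp} for the data $n$, $2L_1^2$, $\tau=1$. Choose
$\lambda\le1/(20L_1^5)$ with $A\le\lambda^{\beta-1}$. Then choose $\delta$ small
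compared with $\lambda$, and finally $\eps$ small.

{\sc Step 1} (\emph{Construction}). Let $W_0=20L\B$, with $\pi_0$ the flatness map
at $x_0$. For $k\ge1$ let $(W_k,\pi_k)$ be an $(L_1,\delta)$-model over
$B_{x_0}(9)$ for the metric $\sd/\lambda^k$. Let $\rho_k$ be $\lambda^k$ times its
function $\rho$. Here and below, balls refer to $\sd$. By \eqref{small},
$(W_k,\rho_k/\lambda^{k+1},\pi_k)$ is a $(2L_1^2,\delta/\lambda)$-model for
$\sd/\lambda^{k+1}$. Note that the constant $2L_1^2$ does not depend on $\lambda$.
Lemma \ref{l:comp} gives $A$-bi-Lipschitz maps
\[
F_k:\big(\pi_k^{-1}(B_{x_0}(8)),\rho_k\big)\to(W_{k+1},\rho_{k+1}),\qquad
\sd(\pi_{k+1}F_k,\pi_k)\le\lambda^{k+1}.
\]
Let $D=L^{-1}\B\subset W_0$. The compositions $H_k=F_{k-1}\cdots F_0$ are defined on
$\overline D$, because their values stay over $B_{x_0}(2)$. The maps $\pi_kH_k$
converge to a map $f:\overline D\to B_{x_0}(3)$ with
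$\sd(f,\pi_kH_k)\le2\lambda^{k+1}$. By (M1), for all $k\geq0$,
\[
L_1^{-1}A^{-k}|u-v|-3\lambda^k\le\sd(f(u),f(v))\le L_1A^k|u-v|+3\lambda^k .
\]
For $u\ne v$, take on the right the $k$ with
$\lambda^{k+1}<|u-v|/2\le\lambda^k$. On the left take the least $k$ with
$\lambda^{k\beta}\le|u-v|/(6L_1)$, which makes the left-hand side at least
$3\lambda^k$. This gives the bounds \eqref{holder}. In particular $f$ is an
embedding.

{\sc Step 2} (\emph{The image}). We claim that a path in
$B_{x_0}(9)\setminus f(\partial D)$ which starts in $f(D)$ stays in $f(D)$. Take $k$
so large that the path is at distance more than $2\lambda^k$ from $f(\partial D)$.
For $x$ on the path let $\varphi_x$ be a chart of $W_k$ at $x$, and put
$t=1/(4L_1^3)$ and
\[
\Sigma_x=\{v\in t\B:\varphi_x(v)\in H_k(\overline D)\}.
\]
By \eqref{small}, $\varphi_x(t\B)$ lies over $B_x(\lambda^k/2L_1)$. Let $u$ be in the
closure of $H_k^{-1}(\varphi_x(t\B))$. By (M1), $H_k$ maps a neighbourhood of $u$ in
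$\overline D$ to points over $B_x(\lambda^k/L_1)$. Hence $u\notin\partial D$, and
$\varphi_x^{-1}H_k$ is defined and bi-Lipschitz near $u$. So $\Sigma_x$ is open by
invariance of domain, and closed in $t\B$ by compactness of $\overline D$. Thus
$\Sigma_x$ is empty or equal to $t\B$.

At the initial point $x=f(u_0)$ we have $H_k(u_0)\in\varphi_x(t\B)$ by
\eqref{small} and the choice of $\lambda$. In the same way
$\varphi_{x'}(0)\in\varphi_x(t\B)$ whenever $\sd(x,x')\le\lambda^{k+1}$. Therefore
$\Sigma_x=t\B$ along the whole path, and every point of the path is within
$\lambda^k$ of $f(\overline D)$. Letting $k\to\infty$ proves the claim.

Balls in $X$ are path connected, so $U=f(D)$ is open. The ball $B_{x_0}(1/2L^2)$
contains $f(0)$, and it misses $f(\partial D)$ because
$\sd(x_0,f(u))\ge L^{-2}-\eps-2\lambda$ on $\partial D$. Hence it lies in $U$. It
remains to rescale $D$ to $\B$.
\end{proof}

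\section{Rigidity results}

\subsection{Metric measure spaces}

\begin{proof}[Proof of Theorem \ref{t:loc}]
Let $L=L(n,\Lambda)$ be as in Theorem \ref{t:ext}, and let $\eps_0$ be the flatness
constant of Theorem \ref{t:reif} for $n,L,\beta$. We claim that if $\eps$ is small,
then $M$ is $(L,\eps_0)$-flat at all points of $B_{x_0}(R/2)$ at all scales at most
$2L^2\eps R$. Theorem \ref{t:reif}, applied with $2L^2r$ in place of $r$, then gives
the result.

If the claim fails, take counterexamples with $\eps\to0$, centre them at the bad
points, and rescale the bad scales to $1$. After normalizing the measures, a
subsequence converges to a $\Lambda$-elliptic $\CD(0,n)$ space $X$ in which
$\sm(B_x(2r))\ge2^n\sm(B_x(r))$ for all $x$ and $r$. By the Bishop--Gromov
inequality, $\sm(B_x(r))/r^n$ does not depend on $r$. Letting $r\to\infty$ shows
that it does not depend on $x$ either. So $X$ is $0$-extremal, up to a constant
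factor in the measure. By Theorem \ref{t:ext} there is an $L$-bi-Lipschitz bijection
$\R^n\to X$ sending $0$ to the base point. Composing it with the Gromov--Hausdorff
approximations shows that the counterexamples are eventually $(L,\eps_0)$-flat at
their base points, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:vol}]
Theorem \ref{t:loc} with $\beta=\frac12$ applies for every $R$. It gives open
$n$-cells $U_j$ with $B_{x_0}(C^j)\subset U_j\subset B_{x_0}(C^{j+1})$, where we may
assume $C>1$. So $M$ is an increasing union of open $n$-cells. By Brown's theorem
\cite{Br}, such a union is homeomorphic to $\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:GN}]
Since $\Theta\le1$ almost everywhere, the Bishop--Gromov inequality gives
$\sm(B_x(r))\le\omega_nr^n$ for a dense set of centres, and hence for all. Theorem A
gives $\sm(B_x(r))\ge\mathsf v(\mathcal C)\omega_nr^n$. Now (i) follows from Theorem
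\ref{t:vol}, and (ii) from Theorem \ref{t:ext}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dense}]
We may assume $K\le0$. Let $v_K(r)$ be the volume of an $r$-ball in the simply
connected $n$-dimensional space form of Ricci curvature $K$. By Bishop--Gromov,
$\Theta(x)=\sup_r\sm(B_x(r))/v_K(r)$, so $\Theta$ is positive and lower
semicontinuous. In particular $\Theta\le1$ everywhere if $\sm=\mathcal H^n$. By
Baire's theorem, the finite function $\Theta$ has a dense set of continuity points.

Let $x_0$ be one of them and let $\eta>0$. Choose $r_0$ with
$\sm(B_{x_0}(r_0))>(1-\eta)\Theta(x_0)v_K(r_0)$. For all $x$ near $x_0$ and all
$r\le r_0$, Bishop--Gromov gives
\[
(1-\eta)\Theta(x_0)\le\sm(B_x(r))/v_K(r)\le(1+\eta)\Theta(x_0).
\]
If $\eta$ and $R$ are small, Theorem \ref{t:loc} applies at $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sphere}]
Let $v(r)$ be the volume of an $r$-ball in $\mathbb S^n$. By the Bonnet--Myers and
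Bishop--Gromov theorems, $M$ is compact and
$(1-\eps)v(r)\le\sm(B_x(r))\le v(r)$ for all $x$ and $r$. For small $\eps$, Theorem
\ref{t:loc} applies at every point with a fixed small $R$. So $M$ is a closed
$n$-manifold, and $B_x(r)$ is contractible in $B_x(Cr)$ for all $r\le r_0$, where
$C$ and $r_0$ depend only on $n$ and $\Lambda$.

Suppose that $M_j$ are counterexamples with $\eps_j\to0$. A subsequence converges to
a $1$-extremal space $X$, to which the preceding paragraph also applies. We show that
$X$ is a sphere. Fix $p\in X$. By Lemma \ref{l:plan} (ii) and compactness there is
$q$ with $\sd(p,q)=\pi$. For each $r\in(0,\pi)$ the balls $B_p(r)$ and $B_q(\pi-r)$
are disjoint and together have full measure. Hence $\sd_p+\sd_q=\pi$, and
$X\setminus\{q\}=B_p(\pi)$.

By Theorem \ref{t:ext} (i), each point of $B_p(\pi)\setminus\{p\}$ lies on a unique
unit speed geodesic $[0,\pi)\to X$ issuing from $p$, which depends continuously on
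the point. Reparametrizing all these geodesics by one increasing homeomorphism of
$[0,\pi)$ gives a homeomorphism of $B_p(\pi)$. Such maps expand a small cell around
$p$ over any given compact subset of $B_p(\pi)$. By Brown's theorem
$B_p(\pi)\cong\R^n$, and so $X\cong\mathbb S^n$.

Compact spaces of dimension at most $n$ with a common local contractibility function
are homotopy equivalent once they are sufficiently Gromov--Hausdorff close (Petersen
\cite{Pet}). So for large $j$ the closed manifold $M_j$ is a homotopy sphere. By the
topological Poincar\'e conjecture, proved by Newman for $n\ge5$, Freedman for $n=4$
and Perelman for $n=3$, and classical for $n=2$, it is homeomorphic to
$\mathbb S^n$. This is a contradiction.
\end{proof}

\subsection{Finsler manifolds}\label{s:smooth}

Let $(M,F)$ be a connected, complete, reversible Finsler $n$-manifold with
fundamental tensor $g_v$ and Busemann--Hausdorff measure $\sm_{BH}$. Assume that
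\begin{equation}\label{unif}
\Lambda^{-1}F(w)^2\le g_v(w,w)\le\Lambda F(w)^2
\qquad\text{for all }x\in M,\ v,w\in T_xM,\ v\ne0 .
\end{equation}
The Hessian of $\frac12(F^*)^2$ is the inverse of the fundamental tensor, so it obeys
the same bounds with respect to the dual norm $F^*$. Since
$\Ch(f)=\frac12\int F^*(Df)^2d\sm_{BH}$, the space is $\Lambda$-elliptic. Moreover
$\Theta\equiv1$, and by Ohta \cite{Oh2} the weighted Ricci bound
$\mathrm{Ric}_n\ge K$ is equivalent to $\CD(K,n)$. Finally, the smooth structure of
$\R^n$ is unique for $n\ne4$. Theorems \ref{t:GN}--\ref{t:sphere} therefore give the
following.

\begin{corollary}{\rm[Almost optimality vs.\ topology]}
There is $\eps=\eps(n,\Lambda)>0$ such that the following holds for every
$(M,F,\sm_{BH})$ as above satisfying \eqref{unif}.
\begin{itemize}
\item[(i)] Let $\mathrm{Ric}_n\ge0$. Suppose that
$\lim_{r\to\infty}\sm_{BH}(B_x(r))/(\omega_nr^n)\ge1-\eps$, which is the case if one
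of {\rm(GN1), (GN2), (LS), (FK)} holds with $\mathsf v(\mathcal C)\ge1-\eps$. Then
$M$ is homeomorphic to $\R^n$, and diffeomorphic to it if $n\ne4$.
\item[(ii)] If $\mathrm{Ric}_n\ge n-1$ and
$\sm_{BH}(M)\ge(1-\eps)\operatorname{Vol}(\mathbb S^n)$, then $M$ is homeomorphic to
$\mathbb S^n$.
\end{itemize}
\end{corollary}

\end{document}
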